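\documentclass[a4paper,11pt,fleqn]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\mM}{\mathcal{M}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\keywords{Intrinsic Baire classes, Baire order, unique predual, Schur property, property (V*), cotype}
\subjclass[2020]{46B04, 46B10, 46B20, 54H05}

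\begin{document}

\title{Banach spaces of Baire order zero need not be unique preduals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the connection between the intrinsic Baire classes of a Banach space and uniqueness of isometric preduals. For every $q>2$ we construct separable Banach spaces $X$ and $Y$ of cotype $q$ with isometric duals such that $X$ has the Schur property and Pe{\l}czy\'nski's property (V*), and so has Baire order $0$, while $Y$ has Baire order $\omega_1$. Thus neither the absence of $c_0$, nor weak sequential completeness, nor property (V*), nor finite cotype forces a space to be the unique predual of its dual. A variant of the construction gives a separable dual space with uncountably many non-isomorphic isometric preduals, none of which contains $c_0$. We also show, by a nonseparable example, that a unique predual need not be strongly unique.
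\end{abstract}

\maketitle

\section{Introduction}

Consider a real Banach space $X$ as a subspace of its bidual. The (intrinsic) \textbf{Baire classes} of $X$, studied by Argyros, Godefroy and Rosenthal \cite{AGR}, start with $X_0^{**}=X$, and for $0<\alpha\leqslant\omega_1$ the class $X_\alpha^{**}$ consists of the weak* limits of sequences in $\bigcup_{\beta<\alpha}X_\beta^{**}$. The first ordinal at which this chain stabilizes is the \textbf{Baire order} $\ord_\bB(X)$. Order $0$ means that $X$ is weakly sequentially complete, and $\cC([0,1])$ has order $\omega_1$. Pelczar-Barwacz, Silber and Wawrzycki \cite{PSW} constructed separable spaces of every order $\alpha\leqslant\omega$, and an $\ell_1$-saturated separable space of order $\omega_1$.

Baire functionals are closely tied to an older question, namely when a Banach space is determined by the norm of its dual.

\begin{definition}
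A \textbf{predual} of a Banach space $D$ is a closed subspace $Z\subset D^*$ such that the evaluation map $D\to Z^*$ is a surjective isometry. A Banach space $X$ is a \textbf{unique predual} if all preduals of $X^*$ are isometric to $X$. It is a \textbf{strongly unique predual} if $X\subset X^{**}$ is the only predual of $X^*$.
\end{definition}

We list the basic examples, referring to \cite{BI} and to Godefroy's survey \cite{Go} for details.
\begin{enumerate}[(i)]
\item If $K$ is an infinite compact metrizable space, then $\cC(K)$ is not a unique predual, because $\cC(K)^*$ depends only on the Borel structure of $K$.
\item Spaces with the Radon--Nikod\'ym property and spaces whose dual does not contain $\ell_1$ are strongly unique preduals. So are preduals of von Neumann algebras \cite{Sa}.
\item Godefroy and Talagrand \cite{GT} proved that spaces with \textbf{property (X)} are strongly unique preduals. This property says that $x^{**}\in X^{**}$ belongs to $X$ whenever
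\begin{equation}\label{eq-X}
x^{**}\Big(w^*\text{-}\sum_n x_n^*\Big)=\sum_n x^{**}(x_n^*)
\end{equation}
for all weakly unconditionally Cauchy series $\sum_n x_n^*$ in $X^*$. It holds in separable weakly sequentially complete Banach lattices and, by a theorem of Pfitzner \cite{Pf}, in all separable $L$-embedded spaces.
\end{enumerate}
Every element of $X^{**}_{\omega_1}$ satisfies \eqref{eq-X} (see \cite[Lemma 2.2]{PSW}), so (X) is a strong form of having Baire order $0$. In between lies Pe{\l}czy\'nski's property (V*) (see \cite{Ed,Pe}):
\[
\text{(X)}\ \Longrightarrow\ \text{(V*)}\ \Longrightarrow\ \ord_\bB(X)=0\ \Longrightarrow\ X\text{ does not contain }c_0 .
\]
To our knowledge, all spaces previously known not to be unique preduals contain $c_0$. This leads to the following question.

\begin{problem}[cf.\ \cite{Go,GT}]\label{Problem-c0}
Is a Banach space which does not contain $c_0$ a unique predual? Is this true at least for weakly sequentially complete spaces, or for spaces with property \textup{(V*)}?
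\end{problem}

Theorem \ref{Theorem-Schur} answers all parts of this question negatively. The counterexample is separable and has, in addition, the Schur property and finite cotype.

The criteria in (ii) and (iii) all give strong uniqueness. A second basic question of the theory is whether the two notions differ at all.

\begin{problem}[see \cite{Go}]\label{Problem-Strong}
Is every unique predual a strongly unique predual?
\end{problem}

The answer is again negative. In Theorem \ref{Theorem-Strong} we obtain a dual space with exactly two preduals, which are isometric to each other.

Our solution of Problem \ref{Problem-c0} rests on the following construction. Here and below $(\varepsilon_i)$ are independent random signs.

\begin{theorem}\label{Theorem-Construction}
For every separable Banach space $E$ and every $m\in\N$ there are separable Banach spaces $X\subset Y$ with the following properties.
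\begin{enumerate}
\item The duals $X^*$ and $Y^*$ are linearly isometric.
\item $X$ has the Schur property and property \textup{(V*)}. In particular, $\ord_\bB(X)=0$.
\item $\ord_\bB(Y)=\omega_1$.
\item All $y_1,\dots,y_m\in Y$ satisfy
\begin{equation}\label{eq-cotype}
\sum_{i=1}^m\|y_i\|^2\leqslant 8\,\E\Big\|\sum_{i=1}^m\varepsilon_iy_i\Big\|^2 .
\end{equation}
\item If $m=1$, then $Y$ contains a $1$-complemented isometric copy of $E$.
\end{enumerate}
\end{theorem}

For large $m$ the space $Y$ has finite cotype. This also sharpens, in one direction, the negative answer given in \cite{PSW} to the question from \cite{AGR} whether order $\omega_1$ implies universality. The example in \cite{PSW} has $\cC([0,1])$ in its bidual, whereas $c_0$ is not even finitely representable in $Y$.

The closest earlier result is Talagrand's \cite{Ta} separable Schur space $X$ with a functional in $X^{**}\setminus X$ which is Borel on the dual ball. It shows that Baire order $0$ does not imply (X), but it does not provide a second predual. In our example a whole second predual consists of Borel functionals (Remark \ref{Remark-Borel}). The isomorphic analogue of Problem \ref{Problem-c0} has long been settled: Bourgain and Delbaen \cite{BD} found a Schur space whose dual is isomorphic to $\cC([0,1])^*$. That space has the Radon--Nikod\'ym property, so it is a strongly unique predual in every equivalent norm.

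Both spaces in Theorem \ref{Theorem-Construction} consist of sequences of continuous $\ell_1$-valued functions on the Cantor set, where each function is partly prescribed by the preceding one. For $X$ the prescribed values are spread over a dense set, and a category argument gives (2). For $Y$ they are confined to a clopen set. A Borel change of variables turns one system of constraints into the other, and, as in (i), the dual does not notice it. Property (4) comes from forcing the functions to lift through a quotient map $\ell_1\to\ell_\infty^m$. Lifting obstructions of a related kind were used in \cite{CCKY} to build twisted sums with $\cC(K)$ spaces.

Our methods leave the following open.

\begin{problem}
Is every space of cotype $2$ a unique predual? Is every separable unique predual strongly unique?
\end{problem}

We close the introduction with notation and a lemma on cotype. Section 2 develops tools for comparing duals and for eliminating unwanted preduals. Theorem \ref{Theorem-Construction} is proved in Section 3, and the answers to Problems \ref{Problem-c0} and \ref{Problem-Strong} are derived in Section 4.

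\subsection*{Basic definitions and notation}

Standard facts on Banach spaces and Borel sets can be found in \cite{AK} and \cite{Ke}. We write $B_X$ for the closed unit ball of $X$. The space $\ell_1$ is indexed by $\N_0=\N\cup\{0\}$, and $(e_j)_{j\geqslant0}$ is its unit vector basis. By the Hahn--Banach theorem, two preduals $Z\subset Z'$ of the same space are equal.

A series $\sum_nx_n^*$ in $X^*$ is \textbf{weakly unconditionally Cauchy} if and only if $\sum_n|x_n^*(x)|<\infty$ for all $x\in X$. The space $X$ has \textbf{property (V*)} if a bounded set $M\subset X$ is relatively weakly compact whenever $\sup_{x\in M}|x_n^*(x)|\to0$ for every such series. It has the \textbf{Schur property} if its weakly compact subsets are norm compact. It has \textbf{cotype $q$} if there is a constant $c$ such that $(\sum_i\|x_i\|^q)^{1/q}\leqslant c\,(\E\|\sum_i\varepsilon_ix_i\|^2)^{1/2}$ for all finite sequences in $X$. A space of finite cotype does not contain $c_0$.

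The next lemma is a standard submultiplicativity argument (cf.\ \cite{MP}).

\begin{lemma}\label{Lemma-cotype}
Let $q>2$ and $m^{1-2/q}>8$. If all $m$-tuples in a Banach space satisfy \eqref{eq-cotype}, then the space has cotype $q$.
\end{lemma}

\begin{proof}
Splitting a random sum into $m$ blocks, we see by induction that \eqref{eq-cotype} holds for $m^n$ vectors with the constant $8^n$. Let $(y_i)$ be a finitely supported sequence with $\|y_1\|\geqslant\|y_2\|\geqslant\dots$ and $\E\|\sum_i\varepsilon_iy_i\|^2\leqslant1$. Deleting terms does not increase this expectation, so $m^n\|y_{m^n}\|^2\leqslant8^n$ for all $n\geqslant0$. Hence
\[
\sum_i\|y_i\|^q\leqslant\sum_{n=0}^\infty m^{n+1}(8/m)^{nq/2},
\]
and the last series converges by the choice of $m$.
\end{proof}

\section{Baire functionals and preduals}

The first part of this section prepares the proof of Theorem \ref{Theorem-Construction}. The second part is used only for Problem \ref{Problem-Strong}.

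\subsection{General facts}

For a compact metrizable space $L$, let $\cC(L,\ell_1)$ and $\bB(L,\ell_1)$ be the spaces of continuous and of bounded Borel maps $L\to\ell_1$, with the supremum norm. Put $\Omega=\{-1,1\}^{\N_0}$, and for $\varphi\in\bB(L,\ell_1)$ define
\[
\widehat\varphi(t,\eta)=\sum_{j=0}^\infty\eta_j\varphi(t)_j,\qquad(t,\eta)\in L\times\Omega .
\]
The function $\widehat\varphi$ is Borel, it is continuous if $\varphi$ is, and $\sup|\widehat\varphi|=\|\varphi\|$. A sequence of functions \textbf{converges boundedly} if it is uniformly bounded and converges in norm at each point. A map is \textbf{$\sigma$-continuous} if it preserves bounded convergence. Recall that the bounded real Borel functions on $L$ form the smallest family which contains $\cC(L)$ and is closed under bounded convergence.

\begin{lemma}\label{Lemma-Borel}
\begin{enumerate}
\item Every $g\in\cC(L,\ell_1)^*$ has a unique $\sigma$-continuous linear extension $\tilde g$ to $\bB(L,\ell_1)$. Moreover, $\|\tilde g\|=\|g\|$.
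\item Let $V$ be a surjective linear isometry of $\bB(L,\ell_1)$ such that $V$ and $V^{-1}$ are $\sigma$-continuous. Then $(Ug)(\psi)=\tilde g(V\psi)$ defines a surjective linear isometry $U$ of $\cC(L,\ell_1)^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the Hahn--Banach and Riesz theorems there is a measure $\mu$ on $L\times\Omega$ with $\|\mu\|=\|g\|$ and $g(\varphi)=\int\widehat\varphi\,d\mu$. The same formula defines $\tilde g$, which is $\sigma$-continuous by dominated convergence. Any two $\sigma$-continuous linear extensions agree on $fe_j$ for continuous $f$, hence for bounded Borel $f$. Every $\varphi\in\bB(L,\ell_1)$ is the bounded limit of the maps $\sum_{j\leqslant n}\varphi(\cdot)_je_j$, so the extensions coincide.

(2) We have $\|U\|\leqslant1$, and $\widetilde{Ug}=\tilde g\circ V$ by uniqueness. Therefore the contraction associated in the same way with $V^{-1}$ is the inverse of $U$.
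\end{proof}

All spaces in our answer to Problem \ref{Problem-c0} have the following form.

\begin{definition}
A \textbf{ladder} is a sequence $(G_k,H_k,\rho_k,J_k)_{k\geqslant0}$, where $G_k,H_k$ are Banach spaces, $\rho_k:G_{k+1}\to H_k$ and $J_k:G_k\to H_k$ are linear contractions, and each $\rho_k^*$ is an isometric embedding. For $1\leqslant p<\infty$, the \textbf{$\ell_p$-kernel} of the ladder is the space
\[
\Big\{(\varphi_k)_k\in\big(\bigoplus G_k\big)_{\ell_p}:\ \rho_k\varphi_{k+1}=\tfrac12J_k\varphi_k\text{ for all }k\geqslant0\Big\}.
\]
\end{definition}

\begin{lemma}\label{Lemma-ladder}
Let $X$ and $X'$ be the $\ell_p$-kernels of ladders $(G_k,H_k,\rho_k,J_k)_k$ and $(G'_k,H'_k,\rho'_k,J'_k)_k$. Suppose that there are surjective linear isometries $U_k:G_k^*\to(G'_k)^*$ and $W_k:H_k^*\to(H'_k)^*$ such that
\begin{equation}\label{eq-intertwine}
U_{k+1}\rho_k^*=(\rho'_k)^*W_k,\qquad U_kJ_k^*=(J'_k)^*W_k,\qquad k\geqslant0 .
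\end{equation}
Then $X^*$ and $(X')^*$ are isometric.
\end{lemma}

\begin{proof}
We have $X=\ker R$, where $R:(\bigoplus G_k)_{\ell_p}\to(\bigoplus H_k)_{\ell_p}$ is given by $(R\varphi)_k=\rho_k\varphi_{k+1}-\frac12J_k\varphi_k$. Let $r$ be the exponent conjugate to $p$. For $\mu\in(\bigoplus H_k^*)_{\ell_r}$,
\[
R^*\mu=(0,\rho_0^*\mu_0,\rho_1^*\mu_1,\dots)-\tfrac12(J_0^*\mu_0,J_1^*\mu_1,J_2^*\mu_2,\dots),
\]
so $\|R^*\mu\|\geqslant\frac12\|\mu\|$. By the closed range theorem, $X^\perp$ is exactly the range of $R^*$. Thus $X^*$ is isometric to the quotient of $(\bigoplus G_k^*)_{\ell_r}$ by this range. The same holds for $X'$ and the corresponding operator $R'$. By \eqref{eq-intertwine}, the surjective isometries $U=\bigoplus U_k$ and $W=\bigoplus W_k$ satisfy $UR^*=(R')^*W$. Hence $U$ maps $X^\perp$ onto $(X')^\perp$ and induces an isometry of the quotients.
\end{proof}

\subsection{Spaces with two given preduals}\label{Section-two}

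Let $D$ be a Banach space with separable preduals $Z_a$ and $Z_b$, and let $\tau_a$ and $\tau_b$ be the corresponding weak* topologies. Denote by $\fF$ the family of all nonempty absolutely convex subsets of $B_D$ which are compact in both topologies. In particular, $B_D\in\fF$.

We first enlarge $D$ so that the norm remembers every member of $\fF$. Marking structure by auxiliary unit vectors is a familiar device in renorming theory, see for instance \cite{Be}. Put $\widetilde D=D\oplus\ell_2(\fF)$ and
\[
\widetilde B=\big\{(d,h):\ \|d\|\leqslant1,\ \|h\|_2\leqslant1,\ |h(C)|+\dist(d,C)\leqslant1\text{ for all }C\in\fF\big\}.
\]
This set is closed, bounded and absolutely convex, and it contains the unit balls of both summands. We equip $\widetilde D$ with the equivalent norm whose unit ball is $\widetilde B$.

\begin{proposition}\label{Prop-marking}
\begin{enumerate}
\item The subspaces $Z_a\oplus\ell_2(\fF)$ and $Z_b\oplus\ell_2(\fF)$ of $\widetilde D^*$ are preduals of $\widetilde D$.
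\item For every predual of $\widetilde D$ and every $C\in\fF$, the set $C\times\{0\}$ is weak* compact.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For $C\in\fF$ the sets $C+rB_D$, $r>0$, are $\tau_a$-compact, so $\dist(\cdot,C)$ is $\tau_a$-lower semicontinuous. Hence $\widetilde B$ is closed in the product of $\tau_a$ and the weak topology of $\ell_2(\fF)$. It is therefore the ball of a dual norm for this weak* topology. The same applies to $\tau_b$.

(2) Let $e_C\in\ell_2(\fF)$ be the unit vector at $C$ and let $v=(0,e_C)$. If $v\pm(d,h)\in\widetilde B$, then $\|e_C\pm h\|_2\leqslant1$, so $h=0$. It follows that $\dist(d,C)=0$, that is, $d\in C$. Conversely, $v\pm(d,0)\in\widetilde B$ for each $d\in C$. Thus
\[
C\times\{0\}=(\widetilde B-v)\cap(v-\widetilde B),
\]
and the right-hand side is weak* compact for every predual.
\end{proof}

A weak topology in which all members of $\fF$ are compact turns out to be a mixture of $\tau_a$ and $\tau_b$, in the following sense.

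\begin{lemma}\label{Lemma-lambda}
Let $Z\subset D^*$ be a subspace separating the points of $D$, and suppose that every $C\in\fF$ is compact in $\tau=\sigma(D,Z)$. Then there is $\lambda\in\R$ such that every bounded sequence which converges to some $d_a$ in $\tau_a$ and to some $d_b$ in $\tau_b$ converges to $(1-\lambda)d_a+\lambda d_b$ in $\tau$.
\end{lemma}

\begin{proof}
After subtracting $d_a$, it suffices to consider the linear space $\mathcal U$ of bounded sequences $u=(u_n)_n$ which are $\tau_a$-null and $\tau_b$-convergent. Write $w(u)$ for the $\tau_b$-limit. For $u\in\mathcal U$ with terms in $B_D$ and $k\in\N$, put
\[
C_k=\Big\{t_0w(u)+\sum_{n\geqslant k}t_nu_n:\ |t_0|+\sum_{n\geqslant k}|t_n|\leqslant1\Big\}.
\]
This is the image of $B_{\ell_1}$ under an operator into $D$. The operator is weak*-to-$\tau_a$ continuous when $\ell_1$ is viewed as $c_0^*$. It is weak*-to-$\tau_b$ continuous when $\ell_1$ is viewed as $c^*$, with $t_0$ the coefficient of the limit functional. Hence $C_k\in\fF$. Since $u$ is $\tau_a$-null, $\bigcap_kC_k=[-1,1]\,w(u)$. The sets $C_k$ are $\tau$-compact, so every $\tau$-cluster point of $u$ is a multiple of $w(u)$. By scaling, this holds for all $u\in\mathcal U$.

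As $B_D$ is $\tau$-compact, it follows that $u$ is $\tau$-null whenever $w(u)=0$. This applies to the difference of any two subsequences of an arbitrary $u\in\mathcal U$. Thus $u$ is $\tau$-Cauchy, and so $\tau$-convergent. Its limit depends only on $w(u)$, depends on it linearly, and is a multiple of it. A linear map for which every nonzero vector is an eigenvector is a scalar multiple of the identity, and this scalar is the required $\lambda$.
\end{proof}

\section{The proof of Theorem \ref{Theorem-Construction}}

Throughout this section a separable Banach space $E$ and a number $m\in\N$ are fixed. We first describe one step of the two ladders and then study their kernels.

\subsection{The basic operators}

Let $\xi^0,\dots,\xi^{2^m-1}$ enumerate $\{-1,1\}^m$, with $\xi^0=(1,\dots,1)$. Define a contraction $Q:\ell_1\to\ell_\infty^m$ by $Qe_n=\xi^n$ for $n<2^m$ and $Qe_n=0$ otherwise. There is a continuous map $s:\ell_\infty^m\to\ell_1$ with
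\[
Qs(v)=v,\qquad\|s(v)\|_1=\|v\|_\infty .
\]
For $m=1$ we take the linear map $s(v)=ve_0$. For $m>1$ we put $s(0)=0$ and
\[
s(v)=\|v\|_\infty\sum_{n<2^m}\ \prod_{i=1}^m\frac12\Big(1+\frac{\xi^n_iv_i}{\|v\|_\infty}\Big)\,e_n,\qquad v\neq0 .
\]
The products in this formula form a probability distribution on $\{-1,1\}^m$ with mean $v/\|v\|_\infty$, which gives both identities.

Let $L$ be the Cantor set, $G=\cC(L,\ell_1)$ and $K=L\times\Omega$. Fix a compatible metric $d$ on $K$ and put
\[
N_j=\{(\kappa,\kappa')\in K^2:\ d(\kappa,\kappa')\leqslant1/j\},\qquad j\in\N .
\]
Split $L$ into three nonempty clopen sets $A$, $L_0$ and $\Delta$. Since $K^m$ and $K^2\times\Omega$ are Cantor sets, we may fix homeomorphisms and identify
\[
A=K^m,\qquad L_0=K^2\times\Omega .
\]
Next, choose pairwise disjoint, compact, nowhere dense sets $L_j\subset\Delta$, $j\in\N$, such that $L_j$ is homeomorphic to $N_j$ and
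\begin{equation}\label{eq-dense}
\text{every nonempty open subset of $\Delta$ contains $L_j$ for infinitely many $j$.}
\end{equation}
To do this, list the nonempty clopen subsets of $\Delta$, each infinitely often. In the $j$-th of them find a nowhere dense Cantor set missing $L_1,\dots,L_{j-1}$, and embed the zero-dimensional compact space $N_j$ in it.

Put $P=\bigcup_{j\geqslant0}L_j$. Let $\theta:P\to K^2$ be the coordinate projection on $L_0$, and a homeomorphism onto $N_j$ on each $L_j$ with $j\geqslant1$. Let $T$ be the topological sum of the compact spaces $A\times\{1,\dots,m\},L_0,L_1,L_2,\dots$, and let
\[
T'=(A\times\{1,\dots,m\})\cup L_0 .
\]
Then $T$ is a locally compact Polish space and $T'$ is a compact open subset of it. The set $P$ inherits the same Borel sets from $T$ as from $L$. The duals of $\cC_0(T)$ and $\cC(T')$ are the spaces $\mM(T)$ and $\mM(T')$ of all finite signed Borel measures.

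\begin{definition}
For $\varphi\in\bB(L,\ell_1)$ we define bounded Borel functions $\rho\varphi$ and $J\varphi$ on $T$. For $t=(\kappa_1,\dots,\kappa_m)\in A$ and $1\leqslant i\leqslant m$, let
\[
\rho\varphi(t,i)=(Q\varphi(t))_i,\qquad J\varphi(t,i)=\widehat\varphi(\kappa_i).
\]
For $j\geqslant0$ and $t\in L_j$ with $\theta(t)=(\kappa,\kappa')$, let
\[
\rho\varphi(t)=\varphi(t)_j,\qquad J\varphi(t)=\tfrac12\big(\widehat\varphi(\kappa)-\widehat\varphi(\kappa')\big).
\]
The restrictions of these functions to $T'$ are denoted by $\rho'\varphi$ and $J'\varphi$.
\end{definition}

All four maps are $\sigma$-continuous linear contractions. Their adjoints will always refer to their restrictions to $G$, described in the next lemma.

\begin{lemma}\label{Lemma-operators}
The operators $\rho,J$ map $G$ into $\cC_0(T)$, and $\rho',J'$ map $G$ into $\cC(T')$. The adjoints $\rho^*$ and $(\rho')^*$ are isometric embeddings.
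\end{lemma}

\begin{proof}
For $\varphi\in G$ the functions $\rho\varphi$ and $J\varphi$ are continuous on each summand of $T$. We have $\sup_{L_j}|\rho\varphi|\to0$ because $\varphi(L)$ is compact in $\ell_1$, and $\sup_{L_j}|J\varphi|\to0$ because $\widehat\varphi$ is uniformly continuous.

Let $h\in B_{\cC_0(T)}$ vanish on $L_j$ for all $j>n$. Choose pairwise disjoint clopen sets $O_j\subset L\setminus A$ with $L_j\subset O_j$, and continuous extensions $h_j:O_j\to[-1,1]$ of $h|_{L_j}$, for $0\leqslant j\leqslant n$. Define $\varphi(t)=s(h(t,1),\dots,h(t,m))$ on $A$, $\varphi(t)=h_j(t)e_j$ on $O_j$, and $\varphi(t)=0$ elsewhere. Then $\varphi\in B_G$. Its coordinates beyond the $n$-th vanish outside $A$, so $\rho\varphi=h$. Hence $\rho(B_G)$ is dense in $B_{\cC_0(T)}$, and the case $n=0$ gives $\rho'(B_G)=B_{\cC(T')}$. This proves the claim about the adjoints.
\end{proof}

\subsection{The spaces $X$ and $Y$ and their duals}

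By the Banach--Mazur theorem we may regard $E$ as a subspace of $G$. Put $G_0=E$, $G_k=G$ for $k\geqslant1$, and $\mathcal G=(\bigoplus_{k\geqslant0}G_k)_{\ell_1}$.

\begin{definition}
We set
\begin{align*}
X&=\{(\varphi_k)_k\in\mathcal G:\ \rho\varphi_{k+1}=\tfrac12J\varphi_k\text{ for all }k\geqslant0\},\\
Y&=\{(\varphi_k)_k\in\mathcal G:\ \rho'\varphi_{k+1}=\tfrac12J'\varphi_k\text{ for all }k\geqslant0\}.
\end{align*}
\end{definition}

These are separable Banach spaces, and $X\subset Y$. By Lemma \ref{Lemma-operators} they are the $\ell_1$-kernels of ladders with $H_k=\cC_0(T)$ and $H'_k=\cC(T')$, respectively.

\begin{proposition}\label{Prop-duals}
The spaces $X^*$ and $Y^*$ are isometric.
\end{proposition}

\begin{proof}
We first absorb the sets $L_j$ into $L_0=K^2\times\Omega$. Pick distinct points $\eta^{j,n}\in\Omega$, $j\geqslant1$, $n\geqslant0$, and define $\zeta:P\to L_0$ by
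\[
\zeta(t)=(\theta(t),\eta^{j,0})\quad(t\in L_j,\ j\geqslant1),\qquad\zeta(u,\eta^{j,n})=(u,\eta^{j,n+1})\quad(u\in N_j),
\]
leaving the remaining points of $L_0$ fixed. Then $\zeta$ is a Borel isomorphism of $P$ onto $L_0$, and $\theta\circ\zeta=\theta$. The set $\Delta\setminus P$ is a dense $G_\delta$ in $\Delta$, hence uncountable, so there is also a Borel isomorphism $\chi:\Delta\setminus P\to\Delta$.

For $t\in L_j$, $j\geqslant1$, let $\pi_t$ be the permutation of $\N_0$ which transposes $0$ and $j$. For all other $t\in L$ let $\pi_t$ be the identity.

We now define Borel automorphisms $\gamma_k$ of $K$ and $\beta_{k+1}$ of $L$ by recursion on $k\geqslant0$. Let $\gamma_0$ be the identity. Given $\gamma_k$, put
\[
\beta_{k+1}=\begin{cases}
\gamma_k\times\dots\times\gamma_k&\text{on }A=K^m,\\
(\gamma_k\times\gamma_k\times\mathrm{id}_\Omega)\circ\zeta&\text{on }P,\\
\chi&\text{on }\Delta\setminus P,
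\end{cases}
\]
and $\gamma_{k+1}(t,\eta)=(\beta_{k+1}(t),\eta\circ\pi_t)$. The three pieces are mapped bijectively onto $A$, $L_0$ and $\Delta$, and
\begin{equation}\label{eq-theta}
\theta\circ\beta_{k+1}=(\gamma_k\times\gamma_k)\circ\theta\quad\text{on }P.
\end{equation}
Define $b_k:T\to T'$ by $b_k(t,i)=(\beta_{k+1}(t),i)$ for $t\in A$ and $b_k(t)=\beta_{k+1}(t)$ for $t\in P$. This is a Borel isomorphism. Taking images of measures under $b_k$ therefore defines a surjective isometry $W_k:\mM(T)\to\mM(T')$.

Let $V_0$ be the identity of $\bB(L,\ell_1)$, and for $k\geqslant1$ put
\[
(V_k\psi)(t)_j=\psi(\beta_k(t))_{\pi_t(j)},\qquad\psi\in\bB(L,\ell_1),\ t\in L,\ j\geqslant0 .
\]
Each $V_k$ satisfies the assumptions of Lemma \ref{Lemma-Borel}(2). Since $\pi_t$ is an involution, $\widehat{V_k\psi}=\widehat\psi\circ\gamma_k$. We claim that
\begin{equation}\label{eq-change}
\rho V_{k+1}\psi=(\rho'\psi)\circ b_k,\qquad JV_k\psi=(J'\psi)\circ b_k,\qquad k\geqslant0 .
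\end{equation}
At a point $(t,i)$ with $t=(\kappa_1,\dots,\kappa_m)\in A$, both sides of the first identity equal $(Q\psi(\beta_{k+1}(t)))_i$, and both sides of the second equal $\widehat\psi(\gamma_k\kappa_i)$. Now let $t\in L_j$, $j\geqslant0$, and $\theta(t)=(\kappa,\kappa')$. As $\pi_t(j)=0$ and $\beta_{k+1}(t)\in L_0$, both sides of the first identity equal $\psi(\beta_{k+1}(t))_0$. By \eqref{eq-theta}, both sides of the second equal $\frac12(\widehat\psi(\gamma_k\kappa)-\widehat\psi(\gamma_k\kappa'))$. This proves \eqref{eq-change}.

Let $U_0$ be the identity of $E^*$. For $k\geqslant1$ let $U_k$ be the isometry of $G^*$ associated with $V_k$ by Lemma \ref{Lemma-Borel}(2). Fix $\mu\in\mM(T)$. The $\sigma$-continuous extensions of $\rho^*\mu$ and $J^*\mu$ are $\varphi\mapsto\int\rho\varphi\,d\mu$ and $\varphi\mapsto\int J\varphi\,d\mu$. Hence \eqref{eq-change} gives
\begin{align*}
(U_{k+1}\rho^*\mu)(\psi)&=\int_T\rho V_{k+1}\psi\,d\mu=\int_{T'}\rho'\psi\,d(W_k\mu),&&\psi\in G_{k+1},\\
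(U_kJ^*\mu)(\psi)&=\int_TJV_k\psi\,d\mu=\int_{T'}J'\psi\,d(W_k\mu),&&\psi\in G_k,
\end{align*}
where for $k=0$ the functional $J^*\mu$ is restricted to $E$. These are the relations \eqref{eq-intertwine}, and Lemma \ref{Lemma-ladder} applies.
\end{proof}

\subsection{Compact sets and cotype}

The constraints on the sets $L_j$, $j\geqslant1$, allow us to detect every failure of compactness in $X$ by an operator into $\ell_1$.

\begin{proposition}\label{Prop-Schur}
Let $M\subset X$ be bounded and not relatively norm compact. Then there is a sequence $(x_n^*)_n$ in $X^*$ such that
\[
\sum_n|x_n^*(x)|\leqslant\|x\|\quad(x\in X),\qquad\limsup_n\ \sup_{x\in M}|x_n^*(x)|>0 .
\]
Consequently, $X$ has property \textup{(V*)} and the Schur property.
\end{proposition}

\begin{proof}
Put $M_k=\{\varphi_k:\varphi\in M\}\subset G$ for $k\geqslant0$.

\textbf{Case 1.} Some $M_k$ is not relatively compact. By the Arzel\`a--Ascoli theorem, the family $\{\widehat{\varphi_k}:\varphi\in M\}$ is not uniformly equicontinuous on $K$. So there is $c>0$ such that for each $j\geqslant1$ we can find $\varphi\in M$ and $(\kappa,\kappa')\in N_j$ with $|\widehat{\varphi_k}(\kappa)-\widehat{\varphi_k}(\kappa')|>4c$. At the point $t\in L_j$ with $\theta(t)=(\kappa,\kappa')$, the definition of $X$ gives
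\[
|\varphi_{k+1}(t)_j|=\tfrac12|J\varphi_k(t)|>c .
\]
Hence, for each $n$, the open set
\[
O_n=\{t\in\Delta:\ |\varphi_{k+1}(t)_j|>c\text{ for some }\varphi\in M\text{ and some }j\geqslant n\}
\]
meets $L_j$ for all $j\geqslant n$. By \eqref{eq-dense} it is dense in $\Delta$. The Baire theorem provides a point $t\in\bigcap_nO_n$, and the functionals $x_n^*(\varphi)=\varphi_{k+1}(t)_n$ are as required.

\textbf{Case 2.} Every $M_k$ is relatively compact. Since $M$ is not, there is $c>0$ with $\sup_{\varphi\in M}\sum_{k\geqslant n}\|\varphi_k\|>c$ for all $n$. Choose pairwise disjoint finite sets $I_n\subset\N$ and $\varphi^n\in M$ with $\sum_{k\in I_n}\|\varphi^n_k\|>c$. For $k\in I_n$ choose $g_k\in B_{G^*}$ with $g_k(\varphi_k^n)=\|\varphi_k^n\|$. Then the functionals $x_n^*(\varphi)=\sum_{k\in I_n}g_k(\varphi_k)$ are as required.

Property (V*) follows at once. Moreover, the operator $x\mapsto(x_n^*(x))_n$ maps $M$ onto a subset of $\ell_1$ which is not relatively compact. Since $\ell_1$ has the Schur property, $M$ is not relatively weakly compact. Thus $X$ has the Schur property.
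\end{proof}

The constraints on $A$ are common to $X$ and $Y$, and they give the cotype estimate.

\begin{proposition}\label{Prop-cotype}
All $m$-tuples in $Y$ satisfy \eqref{eq-cotype}.
\end{proposition}

\begin{proof}
For $v_1,\dots,v_m\in\ell_1$, Khintchine's inequality with the constant from \cite{Sz} and Minkowski's inequality give
\[
\sqrt2\ \E\Big\|\sum_i\varepsilon_iv_i\Big\|_1\geqslant\sum_j\Big(\sum_i(v_i)_j^2\Big)^{1/2}\geqslant\Big(\sum_i\|v_i\|_1^2\Big)^{1/2}.
\]
Let $\varphi^1,\dots,\varphi^m\in Y$ and $k\geqslant0$. Choose $\kappa_i\in K$ with $\widehat{\varphi^i_k}(\kappa_i)=\|\varphi_k^i\|$, and put $t=(\kappa_1,\dots,\kappa_m)\in A$ and $v_i=\varphi^i_{k+1}(t)$. By the definition of $Y$ we have $\|v_i\|_1\geqslant(Qv_i)_i=\frac12\|\varphi_k^i\|$. Therefore
\begin{equation}\label{eq-level}
\Big(\sum_{i=1}^m\|\varphi_k^i\|^2\Big)^{1/2}\leqslant\sqrt8\ \E\Big\|\sum_{i=1}^m\varepsilon_i\varphi^i_{k+1}\Big\| .
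\end{equation}
Summing over $k$ and using Minkowski's inequality again, we obtain
\[
\Big(\sum_{i=1}^m\|\varphi^i\|^2\Big)^{1/2}\leqslant\sqrt8\ \E\Big\|\sum_{i=1}^m\varepsilon_i\varphi^i\Big\|,
\]
which implies \eqref{eq-cotype}.
\end{proof}

\subsection{Baire functionals of $Y$}

The equations defining $Y$ can be solved by a pointwise formula. For $\psi\in\bB(L,\ell_1)$ put
\[
(\Phi\psi)(t)=\begin{cases}
s\big(\widehat\psi(\kappa_1),\dots,\widehat\psi(\kappa_m)\big),&t=(\kappa_1,\dots,\kappa_m)\in A,\\
J\psi(t)\,e_0,&t\in L_0,\\
0,&t\in\Delta .
\end{cases}
\]
The map $\Phi:\bB(L,\ell_1)\to\bB(L,\ell_1)$ is $\sigma$-continuous, it maps $G$ into $G$, and
\begin{equation}\label{eq-section}
\rho'\Phi\psi=J'\psi,\qquad\|\Phi\psi\|=\|\psi\| .
\end{equation}
It is linear if $m=1$.

\begin{proposition}\label{Prop-order}
The space $Y$ has Baire order $\omega_1$.
\end{proposition}

\begin{proof}
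For a bounded Borel function $f$ on $\Delta$, let $\psi_f$ be equal to $fe_0$ on $\Delta$ and to $0$ on $L\setminus\Delta$. Define $Sf\in\mathcal G^{**}$ by
\[
(Sf)\big((g_k)_{k\geqslant0}\big)=\sum_{k=1}^\infty2^{1-k}\,\tilde g_k(\Phi^{k-1}\psi_f).
\]
If $f$ is continuous, then $Sf$ is the element $(0,\psi_f,\frac12\Phi\psi_f,\frac14\Phi^2\psi_f,\dots)$ of $\mathcal G$. It belongs to $Y$ by \eqref{eq-section} and the equality $\rho'\psi_f=0$. If $f_n\to f$ boundedly, then $Sf_n\to Sf$ weak*, because $\Phi$ and the functionals $\tilde g_k$ are $\sigma$-continuous and the series is dominated by a geometric one. Identify $Y^{**}$ with the weak* closure of $Y$ in $\mathcal G^{**}$. Since $Y^{**}_{\omega_1}$ is weak* sequentially closed, it contains $Sf$ for every bounded Borel $f$.

For $t\in\Delta$ define $y_t^*\in Y^*$ by $y_t^*(\varphi)=\varphi_1(t)_0$. The map $t\mapsto y_t^*$ is weak* continuous. By transfinite induction, for each $y^{**}\in Y_\alpha^{**}$ the function $t\mapsto y^{**}(y_t^*)$ is of Baire class $\alpha$. On the other hand, $(Sf)(y_t^*)=f(t)$. For each $\alpha<\omega_1$ the Cantor set $\Delta$ carries a bounded Borel function which is not of Baire class $\alpha$. Hence $Y_\alpha^{**}\neq Y_{\omega_1}^{**}$.
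\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem-Construction}]
Assertions (1)--(4) are Propositions \ref{Prop-duals}, \ref{Prop-Schur}, \ref{Prop-order} and \ref{Prop-cotype}. To prove (5), let $m=1$. By \eqref{eq-section}, the formula $\iota x=(2^{-k-1}\Phi^kx)_{k\geqslant0}$ defines a linear isometry $\iota:E\to Y$. The operator $J'$ preserves norms, so every $\varphi\in Y$ satisfies
\[
\|\varphi_{k+1}\|\geqslant\|\rho'\varphi_{k+1}\|=\tfrac12\|\varphi_k\|,\qquad k\geqslant0 .
\]
Thus $\|\varphi\|\geqslant2\|\varphi_0\|$, and $\varphi\mapsto\iota(2\varphi_0)$ is a contractive projection onto $\iota(E)$.
\end{proof}

\section{Main results}

We begin with the answer to Problem \ref{Problem-c0}.

\begin{theorem}\label{Theorem-Schur}
For every $q>2$ there is a separable Banach space $X$ of cotype $q$, with the Schur property and property \textup{(V*)}, which is not a unique predual. More precisely, $X^*$ is isometric to the dual of a separable space $Y$ of cotype $q$ and of Baire order $\omega_1$. In particular, $Y$ is not even isomorphic to $X$.
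\end{theorem}

\begin{proof}
Use Theorem \ref{Theorem-Construction} with any $E$ and with $m^{1-2/q}>8$, together with Lemma \ref{Lemma-cotype}. The spaces are not isomorphic because their Baire orders differ.
\end{proof}

Without the requirement on cotype, the second predual can contain any given separable space as a complemented subspace.

\begin{theorem}
Every separable Banach space is isometric to a $1$-complemented subspace of a separable space whose dual is isometric to the dual of a separable Schur space with property \textup{(V*)}.
\end{theorem}

\begin{proof}
This is the case $m=1$ of Theorem \ref{Theorem-Construction}.
\end{proof}

An infinite-dimensional Schur space contains $\ell_1$, so the duals above are nonseparable. The first question of Problem \ref{Problem-c0} has a negative answer for separable duals as well.

\begin{theorem}
For every $q>2$ there is a separable Banach space $D$ which has uncountably many pairwise non-isomorphic preduals, and all of whose preduals have cotype $q$.
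\end{theorem}

\begin{proof}
Fix $m$ with $m^{1-2/q}>8$ and put $N=2^m$. Regard $Q$ and $s$ as maps between $\ell_1^N$ and $\ell_\infty^m$, and define $\widehat\varphi$ for $\ell_1^N$-valued maps with $\{-1,1\}^N$ in place of $\Omega$. Let $S_0$ be a countably infinite set and let
\[
S_{k+1}=(S_k\times\{-1,1\}^N)^m,\qquad k\geqslant0 .
\]
Every compact metrizable topology $\tau$ on $S_0$ induces product topologies on the countable sets $S_k$. For these topologies put $G_k=\cC(S_k,\ell_1^N)$, $H_k=\cC(S_{k+1},\ell_\inf^m)$ and
\[
\rho_k\varphi=Q\circ\varphi,\qquad(J_k\varphi)(\kappa_1,\dots,\kappa_m)=\big(\widehat\varphi(\kappa_1),\dots,\widehat\varphi(\kappa_m)\big).
\]
The map $h\mapsto s\circ h$ is a norm-preserving right inverse of $\rho_k$, so these data form a ladder. Let $X_\tau$ be its $\ell_2$-kernel.

The spaces $G_k^*=\ell_1(S_k,\ell_\infty^N)$ and $H_k^*=\ell_1(S_{k+1},\ell_1^m)$ do not depend on $\tau$. Neither do the operators $\rho_k^*$ and $J_k^*$, as one sees by evaluating them on point masses. By Lemma \ref{Lemma-ladder}, all the duals $X_\tau^*$ are isometric to a single space $D$. This space is a quotient of $(\bigoplus G_k^*)_{\ell_2}$, so it is separable.

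Inequality \eqref{eq-level} holds in $X_\tau$ with the same proof. Squaring it and summing over $k$ gives \eqref{eq-cotype}, so $X_\tau$ has cotype $q$. By local reflexivity $D^*$ has cotype $q$, and hence so does every predual of $D$.

Finally, every $\varphi_0\in G_0$ is the initial term of an element of $X_\tau$, obtained by putting $\varphi_{k+1}=\frac12\,s\circ J_k\varphi_k$. Thus $\cC(S_0,\tau)$ is a quotient of $X_\tau$. We use three properties of the Szlenk index, which is an isomorphic invariant (see \cite{La}): it is countable for spaces with separable dual, it does not increase on passing to quotients, and it equals $\omega^{\alpha+1}$ for $\cC([0,\omega^{\omega^\alpha}])$, $\alpha<\omega_1$. It follows that the Szlenk indices of the spaces $X_\tau$ form an unbounded subset of $\omega_1$. So there are uncountably many isomorphism classes among them.
\end{proof}

We turn to Problem \ref{Problem-Strong}. The cardinality of the continuum is denoted by $\mathfrak c$.

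\begin{theorem}\label{Theorem-Strong}
There is a Banach space $X$, isomorphic to $c_0\oplus\ell_2(\mathfrak c)$, such that $X^*$ has exactly two preduals and both are isometric to $X$. Thus $X$ is a unique predual which is not strongly unique.
\end{theorem}

\begin{proof}
Let $S=\N\cup\{a,b\}$, where $a,b$ are two new points. Let $S_a$ be the set $S$ with the compact topology in which $n\to a$ and all points other than $a$ are isolated. Define $S_b$ symmetrically. The space $D=\ell_1(S\times S)$ has the distinct separable preduals
\[
Z_a=\cC(S_a\times S_a),\qquad Z_b=\cC(S_b\times S_b),
\]
both isomorphic to $c_0$. Let $\fF$ and $\widetilde D$ be as in Section \ref{Section-two}. Note that $\fF$ has cardinality $\mathfrak c$. By Proposition \ref{Prop-marking}(1), the spaces $X_a=Z_a\oplus\ell_2(\fF)$ and $X_b=Z_b\oplus\ell_2(\fF)$ are distinct preduals of $\widetilde D$.

Exchanging $a$ and $b$ in both coordinates defines an isometric involution $F$ of $D$ which exchanges $\tau_a$ and $\tau_b$. It therefore permutes $\fF$. Together with the corresponding permutation $e_C\mapsto e_{F(C)}$ of the basis of $\ell_2(\fF)$, it gives a linear bijection of $\widetilde D$ preserving $\widetilde B$. The adjoint of this isometry maps $X_a$ onto $X_b$. Hence $X_a$ and $X_b$ are isometric.

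Now let $\widetilde Z$ be an arbitrary predual of $\widetilde D$, and let $Z\subset D^*$ consist of the restrictions of its elements to $D$. Then $Z$ separates the points of $D$. By Proposition \ref{Prop-marking}(2), Lemma \ref{Lemma-lambda} applies to $\tau=\sigma(D,Z)$ and yields a scalar $\lambda$. We show that $\lambda\in\{0,1\}$.

Write $\delta_{x,y}$, $x,y\in S$, for the unit vectors of $D$. If $n_k\to\infty$ and $l_k\to\infty$, then $\delta_{n_k,l_k}$ tends to $\delta_{a,a}$ in $\tau_a$ and to $\delta_{b,b}$ in $\tau_b$. Hence for every $f\in Z$ the double limit exists and
\[
\lim_{n,l\to\infty}f(\delta_{n,l})=f\big((1-\lambda)\delta_{a,a}+\lambda\delta_{b,b}\big).
\]
Applying Lemma \ref{Lemma-lambda} to one variable at a time, we also get
\begin{align*}
\lim_n\lim_lf(\delta_{n,l})&=\lim_nf\big((1-\lambda)\delta_{n,a}+\lambda\delta_{n,b}\big)\\
&=f\big((1-\lambda)^2\delta_{a,a}+\lambda(1-\lambda)(\delta_{a,b}+\delta_{b,a})+\lambda^2\delta_{b,b}\big).
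\end{align*}
The double limit and the iterated limit must agree. Since $Z$ separates points, comparing the coefficients of $\delta_{a,b}$ gives $\lambda(1-\lambda)=0$.

Suppose that $\lambda=0$, and let $(u_n)_n\subset B_D$ converge to $u$ in $\tau_a$. The ball $B_D$ is compact and metrizable in $\tau_b$, so each subsequence of $(u_n)_n$ has a further subsequence which converges in $\tau_b$. By Lemma \ref{Lemma-lambda}, the latter converges to $u$ in $\tau$. Hence $u_n\to u$ in $\tau$. As $(B_D,\tau_a)$ is metrizable, every $f\in Z$ is $\tau_a$-continuous on $B_D$, and so it belongs to $Z_a$ by the Banach--Dieudonn\'e theorem. Since $\ell_2(\fF)$ is its own dual, we obtain $\widetilde Z\subset X_a$, and therefore $\widetilde Z=X_a$. In the same way, $\lambda=1$ gives $\widetilde Z=X_b$. Thus $X=X_a$ has the required properties.
\end{proof}

\begin{remark}\label{Remark-Borel}
Let $X,Y$ be the spaces of Theorem \ref{Theorem-Construction}. Under the isometry of Proposition \ref{Prop-duals}, an element $\psi\in Y$ becomes the functional on $X^*=\mathcal G^*/X^\perp$ induced by
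\[
(g_k)_{k\geqslant0}\longmapsto g_0(\psi_0)+\sum_{k\geqslant1}\tilde g_k(V_k\psi_k).
\]
This function is weak* Borel on $B_{\mathcal G^*}$. The restriction map $B_{\mathcal G^*}\to B_{X^*}$ is a continuous surjection of compact metrizable spaces, so by Souslin's theorem the induced function on $B_{X^*}$ is Borel too. The second predual of $X^*$ therefore consists of Borel functionals, although $X^{**}_{\omega_1}=X$. In other words, the gap between descriptive and intrinsic Baire classes discovered by Talagrand \cite{Ta} can be wide enough to contain a new predual.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AK} F. Albiac, N. J. Kalton, \emph{Topics in Banach space theory}, 2nd ed., Graduate Texts in Math. 233, Springer, 2016.

\bibitem{AGR} S. A. Argyros, G. Godefroy, H. P. Rosenthal, \emph{Descriptive set theory and Banach spaces}, in: Handbook of the geometry of Banach spaces, Vol. 2, North-Holland, 2003, 1007--1069.

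\bibitem{Be} S. F. Bellenot, \emph{Banach spaces with trivial isometries}, Israel J. Math. 56 (1986), 89--96.

\bibitem{BD} J. Bourgain, F. Delbaen, \emph{A class of special $\mathcal L_\infty$ spaces}, Acta Math. 145 (1980), 155--176.

\bibitem{BI} L. Brown, T. Ito, \emph{Classes of Banach spaces with unique isometric preduals}, Pacific J. Math. 90 (1980), 261--283.

\bibitem{CCKY} F. Cabello S\'anchez, J. M. F. Castillo, N. J. Kalton, D. T. Yost, \emph{Twisted sums with $C(K)$ spaces}, Trans. Amer. Math. Soc. 355 (2003), 4523--4541.

\bibitem{Ed} G. A. Edgar, \emph{An ordering for the Banach spaces}, Pacific J. Math. 108 (1983), 83--98.

\bibitem{Go} G. Godefroy, \emph{Existence and uniqueness of isometric preduals: a survey}, in: Banach space theory (Iowa City, 1987), Contemp. Math. 85, Amer. Math. Soc., 1989, 131--193.

\bibitem{GT} G. Godefroy, M. Talagrand, \emph{Classes d'espaces de Banach \`a pr\'edual unique}, C. R. Acad. Sci. Paris S\'er. I Math. 292 (1981), 323--325.

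\bibitem{Ke} A. S. Kechris, \emph{Classical descriptive set theory}, Graduate Texts in Math. 156, Springer, 1995.

\bibitem{La} G. Lancien, \emph{A survey on the Szlenk index and some of its applications}, Rev. R. Acad. Cienc. Exactas F\'is. Nat. Ser. A Mat. 100 (2006), 209--235.

\bibitem{MP} B. Maurey, G. Pisier, \emph{S\'eries de variables al\'eatoires vectorielles ind\'ependantes et propri\'et\'es g\'eom\'etriques des espaces de Banach}, Studia Math. 58 (1976), 45--90.

\bibitem{PSW} A. Pelczar-Barwacz, Z. Silber, T. Wawrzycki, \emph{Banach spaces with arbitrary finite Baire order}, preprint (2025), arXiv:2509.08906.

\bibitem{Pe} A. Pe{\l}czy\'nski, \emph{Banach spaces on which every unconditionally converging operator is weakly compact}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. 10 (1962), 641--648.

\bibitem{Pf} H. Pfitzner, \emph{Separable $L$-embedded Banach spaces are unique preduals}, Bull. London Math. Soc. 39 (2007), 1039--1044.

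\bibitem{Sa} S. Sakai, \emph{A characterization of $W^*$-algebras}, Pacific J. Math. 6 (1956), 763--773.

\bibitem{Sz} S. J. Szarek, \emph{On the best constants in the Khinchin inequality}, Studia Math. 58 (1976), 197--208.

\bibitem{Ta} M. Talagrand, \emph{A new type of affine Borel function}, Math. Scand. 54 (1984), 183--188.

\end{thebibliography}

\end{document}
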